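\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
{\catcode`@=11\global\let\c@equation=\c@theorem}
\renewcommand{\theequation}{\thetheorem}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\newcommand{\zz}{{\mathbb Z}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\rr}{{\mathbb R}}
\newcommand{\cc}{{\mathbb C}}
\newcommand{\ff}{{\mathbb F}}
\newcommand{\torus}{{\mathbb T}}
\newcommand{\cala}{{\mathcal A}}
\newcommand{\calf}{{\mathcal F}}
\newcommand{\cali}{{\mathcal I}}
\newcommand{\call}{{\mathcal L}}
\newcommand{\cals}{{\mathcal S}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\sign}{\operatorname{sign}}
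\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\LAsy}{\operatorname{LAsy}}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\newcommand{\proof}{\noindent{\bf Proof: }}
\newcommand{\qed}{\qquad\rule{2mm}{2mm}\bigskip}

\begin{document}

\title{On the higher signatures which have\\ the cut and paste property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize, for every discrete group $G$ and in all even dimensions $n\ge 6$, the higher signatures which are invariant under cutting and pasting. They are exactly the signatures with coefficients in a local system of forms in an abelian category with duality. This gives a general answer to a question of Lott. The main step shows that a manifold of dimension $2m\ge 6$ is rationally bordant over $BG$ to a mapping torus if its middle cohomology contains a Lagrangian which is natural in the coefficient module.

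We also prove a necessary and a sufficient condition in terms of the cohomology of $G$. For torsion-free finitely generated nilpotent groups of class two they give the complete answer in degree two, and for many of these groups in all degrees. In each positive even degree we find cut and paste invariant higher signatures which are unbounded on a fixed manifold, and hence do not come from flat hermitian bundles. Deciding the cut and paste property is at least as hard as Hilbert's tenth problem over $\qq$, already for nilpotent groups of class two.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

Let $G$ be a discrete group. Manifolds are smooth, compact and oriented, and $\Omega_n(BG)$ is the bordism group of closed $n$-dimensional manifolds $M$ with a reference map $r\colon M\to BG$. A class $u\in\bigoplus_{i\ge0}H^{n-4i}(BG;\qq)$ defines the higher signature
$$\sign_u(M,r)=\langle\call(M)\cup r^*u,[M]\rangle.$$
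We say that $\sign_u$ has the \emph{cut and paste property}, or is \emph{additive}, in dimension $n$ if
$$\sign_u(M\cup_\phi N^-,r)=\sign_u(M\cup_\psi N^-,s)$$
for all $n$-dimensional manifolds $M,N$, orientation preserving diffeomorphisms $\phi,\psi\colon\partial M\to\partial N$, and reference maps with $r|_M\simeq s|_M$ and $r|_N\simeq s|_N$. Nothing is assumed about the hypersurface $\partial M$. Additivity holds if and only if $\sign_u$ vanishes on all mapping tori with arbitrary reference maps (see \cite[Theorem 1.2]{KKNO} and \cite[Section 1]{LL}).

Lott asked which higher signatures are additive \cite[Section 4.1]{Lott}, and the problem is restated by Leichtnam and L\"uck in the introduction of \cite{LL}. In odd dimensions every bordism class contains a mapping torus \cite{Quinn}, so only $u=0$ qualifies. From now on $n=2m$.

For a left $\qq G$-module $V$ of arbitrary dimension let $V^*=\hom_\qq(V,\qq)$ be the contragredient module. The intersection pairing identifies $H^m(M;V^*)$ with the dual of $H^m(M;V)$. A \emph{natural Lagrangian} for $(M,r)$ is a choice of subspaces $L(V)\subset H^m(M;V)$, one for each $V$, which is respected by all homomorphisms of $\qq G$-modules and satisfies
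$$L(V^*)=L(V)^\perp.$$

\begin{theorem}\label{the:lagrangian}
Let $M$ be a closed $2m$-dimensional manifold with a reference map $r\colon M\to BG$.
\begin{enumerate}
\item If $[M,r]\in\Omega_{2m}(BG)$ is represented by a mapping torus, then $(M,r)$ has a natural Lagrangian;
\item If $m\ge3$ and $(M,r)$ has a natural Lagrangian, then $128\cdot[M,r]$ is represented by a mapping torus.
\end{enumerate}
\end{theorem}

This leads to a description of all additive higher signatures. Let $\cala$ be an essentially small $\qq$-linear abelian category with duality. Let $W^{\pm}(\cala)$ be the Witt group of nonsingular $\pm$-symmetric forms in $\cala$ modulo forms with a Lagrangian subobject \cite{QSS}. A \emph{coefficient system} is an object $V$ of $\cala$ with a nonsingular symmetric form and an action of $G$ by isometries. The cellular $\zz G$-chain complex of the $G$-covering $\overline M$ is finitely generated free. Hence $H^m(M;V)$ is defined as an object of $\cala$, and Poincar\'e duality gives it a nonsingular $(-1)^m$-symmetric form. Denote its class by
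$$w(M,r;V)\in W^{(-1)^m}(\cala).$$
If $\cala$ is the category of finite-dimensional complex vector spaces with the conjugate duality, this is the signature with coefficients in a flat, possibly indefinite, hermitian bundle.

\begin{theorem}\label{the:classification}
Let $G$ be any group, $n=2m\ge6$ and $u\in\bigoplus_{i\ge0}H^{n-4i}(BG;\qq)$. The following assertions are equivalent.
\begin{enumerate}
\item The higher signature $\sign_u$ is additive in dimension $n$;
\item It vanishes on every closed $n$-dimensional $(M,r)$ with a natural Lagrangian;
\item There are a category $\cala$ and a coefficient system $V$ as above, and a homomorphism $\varphi\colon W^{(-1)^m}(\cala)\to\qq$, such that
$$\sign_u(M,r)=\varphi\bigl(w(M,r;V)\bigr)\qquad\text{for all }[M,r]\in\Omega_n(BG).$$
\end{enumerate}
\end{theorem}

So the argument behind Novikov's additivity of the ordinary signature accounts for all additive higher signatures, once it is carried out in an arbitrary abelian category. Next we give two conditions which can be checked in the cohomology of $G$. For a finitely generated free abelian group $Q$ we identify $H_j(BQ;\qq)$ with $\Lambda^jQ_\qq$, and $H^j(BQ;\qq)$ with the alternating $j$-forms on $Q$.

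\begin{theorem}\label{the:conditions}
Let $G$ be any group.
\begin{enumerate}
\item Necessary condition\\[1mm]
Let $Z\subset G$ be a finitely generated free abelian central subgroup. If $\sign_u$ is additive in an even dimension $n\ge6$, then $u$ lies in the image of $H^*(B(G/Z);\qq)$;
\item Sufficient condition\\[1mm]
Let $p\colon G\to Q$ be a homomorphism to a finitely generated free abelian group and let $v\in H^{2k}(BQ;\qq)$, $k\ge1$. Suppose that
$$v(x,y,-,\ldots,-)=0$$
for all $x,y\in Q$ such that $x\wedge y$ lies in the image of $p_*\colon H_2(BG;\qq)\to\Lambda^2Q_\qq$. Then $\sign_{p^*v}$ is additive in all dimensions.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:nilpotent}
Let $G$ be a finitely generated torsion-free nilpotent group of class at most two, with center $Z$.
\begin{enumerate}
\item Let $u\in H^2(BG;\qq)$ and $n\equiv2\bmod4$. Then $\sign_u$ is additive in dimension $n$ if and only if $u$ vanishes on every torus $T^2\to BG$;
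\item Suppose that any two commuting elements of $G$ have linearly dependent images in $G/Z$. Let $n\ge6$ be even and $u\in\bigoplus_{i\ge0}H^{n-4i}(BG;\qq)$. Then $\sign_u$ is additive in dimension $n$ if and only if $u$ lies in the image of $H^*(B(G/Z);\qq)$.
\end{enumerate}
\end{corollary}

The signature of $M$ with coefficients in a flat hermitian bundle is bounded by the rank of the bundle times the number of cells of $M$. To our knowledge all previously known additive higher signatures obey such a bound. The first part of the next corollary shows that this is not a general rule, so that more general categories are really needed in Theorem \ref{the:classification}.

\begin{corollary}\label{cor:examples}
\begin{enumerate}
\item Unbounded invariants\\[1mm]
For each $k\ge1$ there are a group $G$ as in Corollary \ref{cor:nilpotent} and a class $u\in H^{2k}(BG;\qq)$ such that $\sign_u$ is additive in all dimensions and $r\mapsto\sign_u(M,r)$ is unbounded for some fixed manifold $M$;
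\item Diophantine equations\\[1mm]
To a finite system of polynomial equations with integer coefficients one can effectively assign a group $G$ as in Corollary \ref{cor:nilpotent} and a class $u\in H^2(BG;\qq)$ with the following property. In each dimension $n\equiv2\bmod4$, $\sign_u$ is additive if and only if the system has no rational solution.
\end{enumerate}
\end{corollary}

A negative solution of Hilbert's tenth problem over $\qq$ is given in the recent preprint \cite{OpenAI}. Granting it, Lott's problem has no algorithmic answer even for nilpotent groups of class two. We do not use \cite{OpenAI} otherwise.

Theorem \ref{the:classification} is a structural characterization, and evaluating it for a given group remains a separate task. We do not carry this out for general hyperbolic groups or for nilpotent groups of higher class. We also do not know whether the theorem holds for $n=4$.

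We close the introduction with the relation to earlier work. Leichtnam, Lott and Piazza \cite{LLP} and Leichtnam and L\"uck \cite{LL} prove the cut and paste formula for all $u$, under a spectral gap condition on the hypersurface and a hypothesis on $G$ which implies the Novikov Conjecture. Following an idea of Weinberger, the gap is used in \cite{LL} to truncate a chain complex in the middle degree. Our Lemma \ref{lem:surgery} is a variant of this truncation.

For arbitrary hypersurfaces, Neumann \cite{Neumann} settled the case $n=2$, where tori are the only mapping tori. The known additive classes in higher dimensions come from flat hermitian bundles; see Lusztig \cite{Lusztig}, Neumann \cite{Neumann}, Gromov \cite[\S$8\frac12$]{Gromov} and, most recently, Manin, Tshishiku and Weinberger \cite{MTW}. Quinn \cite{Quinn} and Ranicki \cite{Ranicki98} showed that a manifold is bordant to a mapping torus exactly when an element of a Witt group of asymmetric forms vanishes. We use their theorem. These groups have been difficult to work with (compare the discussion in \cite[Section 2.1]{MTW}). The new point of Theorem \ref{the:lagrangian} is that, up to bounded torsion, the obstruction can be read off from ordinary twisted cohomology.

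The definable subfunctors of Section \ref{sec:asymmetric} and their duality are the pp-formulas and the elementary duality of the model theory of modules \cite{Prest}. Lemma \ref{lem:singular} adapts the bordism invariance of the signature of spaces with strata of even codimension \cite{GM}. Lemma \ref{lem:orders} uses the methods of Bieri and Strebel \cite{BS} and is close to results of Brookes and Groves on quantum tori \cite{BG}. Lemma \ref{lem:hodge} is a consequence of Deligne's theory of weights of a kind familiar in tropical geometry \cite{IKMZ}.

\section{Natural Lagrangians and bordism}

A \emph{self-dual functor} is an additive functor $H$ from $\qq G$-modules to $\qq$-vector spaces together with a natural isomorphism $H(V^*)\cong H(V)^*$. Natural Lagrangians for $H$ are defined as above. Every $2m$-dimensional symmetric Poincar\'e $\zz G$-chain complex $C_*$ in the sense of \cite{Ranicki80} gives a self-dual functor $V\mapsto H^m(\hom_{\zz G}(C_*,V))$. In this section and the next, $L$-groups are formed with finitely generated free modules.

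\begin{lemma}\label{lem:cancel}
If the self-dual functors $H$ and $H\oplus H'$ have natural Lagrangians, then so does $H'$.
\end{lemma}
\proof Let $L\subset H$ and $N\subset H\oplus H'$ be natural Lagrangians. Let $L'$ be the projection of $N\cap(L\oplus H')$ to $H'$. For subspaces of any vector space, the annihilator of an intersection is the sum of the annihilators. Hence $\xi'\in L'(V)^\perp$ if and only if $(0,\xi')$ lies in $N(V^*)+(L(V^*)\oplus0)$. This says that $\xi'\in L'(V^*)$. \qed

\begin{lemma}\label{lem:bordism}
\begin{enumerate}
\item Whether a Poincar\'e complex has a natural Lagrangian depends only on its class in $L^{2m}(\zz G)$;
\item A $2m$-dimensional mapping torus has a natural Lagrangian for every reference map;
\item For every coefficient system $V$ in a category $\cala$, the class $w(M,r;V)$ defines a homomorphism on $\Omega_{2m}(BG)$ which vanishes on mapping tori.
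\end{enumerate}
\end{lemma}
\proof (a) For a geometric or algebraic nullbordism $W$ of $M$ consider the exact sequence
$$H^m(W;V)\to H^m(M;V)\to H^{m+1}(W,M;V).$$
The transpose of the second map for $V$ is, up to sign, the first map for $V^*$. So the image of the first map is a natural Lagrangian. Apply this to a bordism between two complexes and use Lemma \ref{lem:cancel}.
\\[1mm]
(b) Let $T$ be a mapping torus with fiber $F$. In the Wang sequence
$$H^{m-1}(F;V)\to H^m(T;V)\to H^m(F;V)$$
the first map is the Gysin map. It is the transpose of the restriction, so its image is a natural Lagrangian.
\\[1mm]
(c) Both exact sequences and their dualities come from $\zz G$-chain maps of finitely generated free complexes. They therefore exist in $\cala$, where they give Lagrangian subobjects. \qed

Theorem \ref{the:lagrangian} (a) follows from Lemma \ref{lem:bordism} (a) and (b). The next lemma allows the reference map on a nullbordism to have singularities.

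\begin{lemma}\label{lem:singular}
Let $W$ be a $(2m+1)$-dimensional manifold with boundary $M$. Let $N_1,\ldots,N_l$ be closed submanifolds of codimension two in the interior of $W$ which are in general position. If $r\colon M\to BG$ extends to $W-\bigcup N_i$, then $(M,r)$ has a natural Lagrangian.
\end{lemma}
\proof Put $d=2m+1$ and let $X$ be the interior of $W$. Stratify $X$ by the sets $X_s$ of points lying on exactly $s$ of the $N_i$. The codimension of $X_s$ is $2s$. A $\qq G$-module $V$ gives a local system on $X_0$. Let $\cali(V)$ be Deligne's complex, obtained from it by pushing forward across $X_1,X_2,\ldots$ and truncating at the $s$-th step in degrees $\le s-1$. It is functorial in $V$.

Consider bounded complexes extending $V$ whose cohomology sheaves are locally constant on the strata. Among them $\cali(V)$ is characterized, up to canonical isomorphism, by
$$H^q(i_x^*\cali)=0\ \text{ for }q\ge s,\qquad H^q(i_x^!\cali)=0\ \text{ for }q\le d-s\qquad(x\in X_s,\ s\ge1);$$
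see \cite[Sections 3 and 4]{GM}. This characterization does not use finite-dimensionality of $V$. Every point has a basis of conical neighborhoods. So the Verdier dual $\mathbb D\cali(V)$ again has locally constant cohomology on the strata, and its stalks and costalks are the algebraic duals of the costalks and stalks of $\cali(V)$. The substitution $q\mapsto d-q$ exchanges the two conditions. Hence $\mathbb D\cali(V)[-d]\cong\cali(V^*)$, and
$$H^{m+1}_c(X;\cali(V))^*\cong H^m(X;\cali(V^*)).$$
A collar of $M$ gives the exact sequence
$$H^m(X;\cali(V))\to H^m(M;V)\to H_c^{m+1}(X;\cali(V)).$$
The transpose of its second map is, up to sign, the first map for $V^*$. So the image of the first map is a natural Lagrangian. \qed

\section{Computations in asymmetric $L$-groups}\label{sec:asymmetric}

We recall what we need from \cite{Ranicki98}. An $n$-dimensional asymmetric Poincar\'e complex over a ring with involution $R$ is a finitely generated free chain complex $C_*$ with a chain equivalence $\lambda\colon C^{n-*}\to C_*$. No symmetry is required. A nullbordism consists of a chain map $j\colon C_*\to D_*$ and a nullhomotopy of $j\lambda j^*$ which makes
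$$D^{n-*}\xrightarrow{\lambda j^*}C_*\xrightarrow{j}D_*$$
a homotopy fiber sequence. (The corresponding condition for $\lambda^*$ follows by dualizing.) The bordism group is denoted by $\LAsy^n(R)$. Forgetting the symmetry gives a homomorphism $L^n(R)\to\LAsy^n(R)$. The image of the symmetric signature $\sigma(M,r)\in L^n(\zz G)$ is called the asymmetric signature.

\begin{theorem}[Quinn, Ranicki]\label{the:quinn}
A closed connected manifold $M$ of dimension $n\ge6$ whose asymmetric signature in $\LAsy^n(\zz\pi_1(M))$ vanishes has an open book decomposition.
\end{theorem}

See \cite[Theorem 1.1]{Quinn} and \cite[29.16 and 29.17]{Ranicki98}. An open book with any reference map is bordant to a mapping torus \cite[1.2 and 6.4]{KKNO}.

Put $R=\zz G$. Let $(P,h)$ be a nonsingular $(-1)^m$-symmetric form on the right module $P=R^d$. Its self-dual functor is $V\mapsto V^d$ with the pairing $\langle x,\xi\rangle=\xi(hx)$. A \emph{complex over $P$} is a complex $K=(c\colon R^a\to R^b)$ in degrees $0$ and $-1$ together with a chain map $p\colon K\to P$, where $P$ sits in degree $0$. A \emph{map over $P$} is a chain map $f\colon K\to K'$ with $p'f\simeq p$. For a left $R$-module $V$ put
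$$S_K(V)=\{py\mid y\in V^a,\ cy=0\}\subset V^d.$$
This is the image of $H_0(K\otimes_RV)$. We call subfunctors of the form $S_K$ \emph{definable}. They commute with products and directed colimits. Finite sums of definable subfunctors are definable.

Let $K^\perp$ be the homotopy fiber of $p^*h\colon P\to K^{-*}$. It is again a complex over $P$, with differential $(p^*h,-c^*)\colon P\oplus R^b\to R^a$. Dualizing the fiber sequence $K^\perp\to P\to K^{-*}$ shows that $K^{\perp\perp}$ is equivalent to $K$ over $P$. Signs do not matter here, since $(K,p)\cong(K,-p)$. For $S=S_K$ put $S^\perp=S_{K^\perp}$. Then $S^\perp(V)=\{x\mid p^*hx\in c^*V^b\}$. With $V^\vee=\hom_\zz(V,\qq/\zz)$ this gives
\begin{equation}\label{eq:perp}
S^\perp(V)=\{x\in V^d\mid\langle x,\xi\rangle=0\text{ for all }\xi\in S(V^\vee)\}.
\end{equation}
For $\qq G$-modules the same formula holds with $V^*$ in place of $V^\vee$. So $S\mapsto S^\perp$ is an order reversing involution on definable subfunctors, and $(S+S')^\perp=S^\perp\cap S'^\perp$.

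\begin{lemma}\label{lem:factor}
If $S_K(V)\subset S_{K'}(V)$ for all $R$-modules $V$, then there is a map $K\to K'$ over $P$. The same holds over $\qq G$.
\end{lemma}
\proof Let $V$ be the module with generators $y=(y_1,\ldots,y_a)$ and relations $cy=0$. Then $py\in S_{K'}(V)$. So there is a matrix $f_0$ with $c'f_0y=0$ and $p'f_0y=py$. Every matrix annihilating $y$ is a left multiple of $c$. Hence $c'f_0=f_{-1}c$ and $p'f_0-p=\delta c$ for some matrices $f_{-1}$ and $\delta$. These are the required chain map and homotopy. \qed

The next three lemmas turn a natural Lagrangian into an asymmetric nullbordism.

\begin{lemma}\label{lem:definable}
If $(P,h)$ has a natural Lagrangian $L$, then there is a definable $S$ with $S(V)=S^\perp(V)$ for all $\qq G$-modules $V$.
\end{lemma}
\proof In this proof all modules are $\qq G$-modules. On them, matrices over $\qq G$ define the same subfunctors as matrices over $\zz G$, by clearing denominators. Let $\cals$ be the directed set of definable subfunctors contained in $L$.

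First we show $L=\bigcup_{S\in\cals}S$. Write $V$ as a directed colimit of finitely presented modules $V_i$ and put $E=\bigoplus V_i$. The map $E\to V$ is a pure epimorphism, so $V^*\to E^*$ is a split injection of modules. By naturality $L(E)=\bigoplus L(V_i)$. Suppose that $\xi\in(V^*)^d$ annihilates the image of $L(E)$. Then $\xi$ maps into $L(E)^\perp=L(E^*)$. Applying the retraction gives $\xi\in L(V^*)=L(V)^\perp$. Hence $L(E)\to L(V)$ is surjective, and each element of $L(V)$ comes from some $x\in L(V_i)$. Present $V_i$ by generators $y$ and relations $cy=0$, and write $x=py$. The definable subfunctor given by $(c,p)$ consists of the images of $x$ under homomorphisms. It therefore belongs to $\cals$, which proves the claim.

By \eqref{eq:perp} we have $S\subset S^\perp$ for all $S\in\cals$. Suppose that equality never holds. Choose modules $V_S$ and elements $x_S\in S^\perp(V_S)-S(V_S)$. Let $x$ be the image of $(x_S)$ in $U^d$, where
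$$U=\varinjlim_{S\in\cals}\ \prod_{S'\supset S}V_{S'}.$$
For $S'\supset S$ the element $x_{S'}$ lies in $S^\perp(V_{S'})$ but not in $S(V_{S'})$. Hence $x$ lies in every $S^\perp(U)$ and in no $S(U)$. By the first step $x\notin L(U)$. So $\langle x,\xi\rangle\ne0$ for some $\xi\in L(U)^\perp=L(U^*)$. Again by the first step, $\xi\in S(U^*)$ for some $S\in\cals$. This contradicts $x\in S^\perp(U)$. \qed

\begin{lemma}\label{lem:integral}
Suppose that $S$ is definable and $S=S^\perp$ on $\qq G$-modules. Then $(P,h)^{\oplus8}$ has a definable subfunctor $T$ with $T=T^\perp$ on all $\zz G$-modules.
\end{lemma}
\proof Apply Lemma \ref{lem:factor} over $\qq G$ in both directions and clear denominators. We get an integer $\nu\ge2$ with $\nu S\subset S^\perp$ and $\nu S^\perp\subset S$ on all $\zz G$-modules. Put $S_1=S+S^\perp$ and $S_0=S_1^\perp=S\cap S^\perp$. Then $S_0^\perp=S_1$ and $\nu S_1\subset S_0$.

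Write $\nu-1$ as a sum of four squares. Multiplication by the corresponding quaternion is an integral $4\times4$ matrix $J$ with $J^tJ=JJ^t=(\nu-1)\cdot\id$. Define
$$T=S_0^8+\{(x,Jx)\mid x\in S_1^4\}.$$
By \eqref{eq:perp},
$$T^\perp=\{(x,y)\in S_1^4\oplus S_1^4\mid x+J^ty\in S_0^4\}.$$
On $(S_1/S_0)^4$ we have $J^tJ=JJ^t=-\id$. There $x+J^ty=0$ is equivalent to $y=Jx$. Hence $T^\perp=T$. \qed

\begin{lemma}\label{lem:whitehead}
If $(P,h)$ has a definable subfunctor $S$ with $S=S^\perp$ on all $\zz G$-modules, then $(P,h)^{\oplus2}$, placed in degree $m$, represents zero in $\LAsy^{2m}(\zz G)$.
\end{lemma}
\proof Write $S=S_K$ and $K'=K^\perp$. Lemma \ref{lem:factor} gives maps $f\colon K\to K'$ and $g\colon K'\to K$ over $P$. They need not be equivalences. However, as in Whitehead's lemma, the chain map $e\colon K\oplus K'\to K'\oplus K$ given by
$$e=\mat{2f-fgf}{fg-1}{1-gf}{g}=\mat1f01\mat10{-g}1\mat1f01\mat0{-1}10$$
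is an isomorphism. From $p'f\simeq p$ and $pg\simeq p'$ we get
$$p'(2f-fgf)\simeq p,\qquad p'(fg-1)\simeq0,\qquad p(1-gf)\simeq0,\qquad pg\simeq p'.$$
So $e$ is a map over $P\oplus P$.

Put $E=K\oplus K'$. Then $E^\perp=K'\oplus K^{\perp\perp}\simeq K'\oplus K$ over $P\oplus P$. Thus $e$ gives an equivalence $E\to E^\perp$ over $P\oplus P$. By the definition of $E^\perp$ as a homotopy fiber, this is a nullhomotopy of the composite
$$E\to P\oplus P\to E^{-*}$$
which makes it a fiber sequence. After shifting degrees by $m$ this is an asymmetric nullbordism. \qed

\noindent{\bf Proof of Theorem \ref{the:lagrangian} (b):}
By Lemma \ref{lem:bordism} (a) we may assume that $M$ is connected. The cokernel of the symmetrization $L_{2m}(\zz G)\to L^{2m}(\zz G)$ is annihilated by $8$, and every element of $L_{2m}(\zz G)$ is represented by a form \cite[Sections 4, 5 and 8]{Ranicki80}. Hence $8\cdot\sigma(M,r)$ is represented by a nonsingular form $(P,h)$ in degree $m$. It has a natural Lagrangian by Lemma \ref{lem:bordism} (a). Lemmas \ref{lem:definable}, \ref{lem:integral} and \ref{lem:whitehead} show that $(P,h)^{\oplus16}$ is asymmetrically nullbordant. So the asymmetric signature of $128\cdot[M,r]$ vanishes in $\LAsy^{2m}(\zz G)$.

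This is expressed by finitely many matrix equations. Hence it already holds over a finitely presented group $\pi$ such that $r$ factors as $M\to B\pi\to BG$. By surgery in dimensions $0$ and $1$, the disjoint union of $128$ copies of $M$ is bordant over $B\pi$ to a connected manifold $M'$ with $\pi_1(M')\xrightarrow{\cong}\pi$. The asymmetric signature is a bordism invariant. So $M'$ is an open book by Theorem \ref{the:quinn}, and is bordant over $BG$ to a mapping torus. \qed

\noindent{\bf Proof of Theorem \ref{the:classification}:}
The implication (a) $\Rightarrow$ (b) follows from Theorem \ref{the:lagrangian} (b), and (c) $\Rightarrow$ (a) follows from Lemma \ref{lem:bordism} (c).

For (b) $\Rightarrow$ (c) let $U$ be the forgetful functor from $\qq G$-modules to vector spaces. Let $\cala$ be the smallest full subcategory of the functor category which contains $U$ and is closed under finite sums, kernels and cokernels. This is the free abelian category on $\qq G$. It carries the duality $D$ of Auslander, Gruson and Jensen, for which $DU=U$ and $DF(V^*)\cong F(V)^*$ naturally in $F$ and $V$ \cite[Chapter 10]{Prest}. The group $G$ acts on $U$ by isometries, and $H^m(M;U)$ is the functor $V\mapsto H^m(M;V)$ with its intersection pairing.

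A Lagrangian subobject of a form in $\cala$ is a natural Lagrangian. If $w(M,r;U)=0$, then $H^m(M;U)\oplus H_1\cong H_2$ for forms $H_1$ and $H_2$ with Lagrangian subobjects. So $(M,r)$ has a natural Lagrangian by Lemma \ref{lem:cancel}. By (b), $\sign_u$ therefore factors through the image of the homomorphism $w(-;U)$ on $\Omega_n(BG)$. Since $\qq$ is divisible, it extends to a homomorphism $\varphi$ on $W^{(-1)^m}(\cala)$. \qed

\noindent{\bf Proof of Theorem \ref{the:conditions} (a):}
It suffices to show that $u$ vanishes on every $\alpha\in\bigoplus_iH_{n-4i}(BG;\qq)$ which maps to zero in the homology of $B(G/Z)$. The map $[M,r]\mapsto r_*(\call(M)\cap[M])$ has a natural rational section: represent homology classes by framed manifolds and multiply by powers of $\cc\mathbb P^2$. So a non-zero multiple of $\alpha$ equals $r_*(\call(M)\cap[M])$ for some $(M,r)$ which bounds a manifold $W$ over $B(G/Z)$.

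Let $l$ be the rank of $Z$. The fibration $BG\to B(G/Z)$ is the fiber product of the circle bundles of $l$ complex line bundles. The lift $r$ gives nowhere vanishing sections of these line bundles over $M$. Extend them generically over $W$. Their zero sets $N_1,\ldots,N_l$ are in general position, and $r$ extends to $W-\bigcup N_i$. By Lemma \ref{lem:singular}, $(M,r)$ has a natural Lagrangian. Hence $\sign_u(M,r)=0$ by Theorem \ref{the:classification}. \qed

\section{Jump loci and $L^2$-Betti numbers}

Throughout this section
$$1\to Z\to\Gamma\xrightarrow{p}Q\to1$$
is a central extension with $Z$ and $Q$ finitely generated free abelian. Choose lifts $\overline x\in\Gamma$ of the elements $x\in Q$, with $\overline 0=1$. A \emph{commuting plane} is a subgroup of $Q$ of rank two whose preimage in $\Gamma$ is abelian. The ring $\cc\Gamma$ is a Noetherian domain of finite global dimension. For a $\Gamma$-covering $\overline M\to M$, the $L^2$-Betti number $b_m^{(2)}(\overline M)$ vanishes if and only if $H_m(\overline M;\cc)$ is a torsion $\cc\Gamma$-module \cite[Chapter 10]{Lueck}. We use the condition only in the latter form.

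We will derive Theorem \ref{the:conditions} (b) from the following vanishing theorem. Unlike the vanishing result at the end of \cite[Section 2]{LL}, it needs no spectral gap.

\begin{theorem}\label{the:vanishing}
Let $v\in H^{2k}(BQ;\qq)$, $k\ge1$, satisfy $v(x,y,-,\ldots,-)=0$ whenever $x$ and $y$ lie in a commuting plane. Let $M$ be a closed $2m$-dimensional manifold with a reference map $r\colon M\to B\Gamma$ such that $b_m^{(2)}(\overline M)=0$. Then $\sign_{p^*v}(M,r)=0$.
\end{theorem}

The plan is to move the symmetric signature into codimension two, to show that its support is governed by commuting planes, and to specialize the commutators to roots of unity, where Hodge theory applies. We may assume that $Q$ has rank $d\ge2k$.

Let $\ff$ be the field of fractions of $\cc Z$ and put
$$A=\ff\otimes_{\cc Z}\cc\Gamma=\bigoplus_{x\in Q}\ff\,\overline x.$$
This is again a Noetherian domain of finite global dimension. For a subgroup $B\subset Q$ let $A_B$ be the subalgebra spanned by the $\overline x$ with $x\in B$. Call an $A$-module \emph{small} if, for every $B$ with $Q/B\cong\zz$, each of its elements is annihilated by a non-zero element of $A_B$. Subquotients of small modules are small. In this section $L$-groups are formed with arbitrary bounded complexes of finitely generated projective modules. This is harmless because our rings contain $1/2$.

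\begin{lemma}\label{lem:surgery}
Under the assumption of Theorem \ref{the:vanishing}, the symmetric signature of $(M,r)$ in $L^{2m}(A)$ is represented by a Poincar\'e complex $C'$ with small homology.
\end{lemma}
\proof Let $(C,\phi)$ be the Poincar\'e complex of $M$ over $A$. Choose a bounded finitely generated projective complex $K$ in degrees $\ge m$ and a chain map $\iota\colon K\to C$ which is bijective on $H_i$ for $i\ge m$. Put $E=K^{2m-*}$. It lies in degrees $\le m$, and $H_m(E)=\hom_A(H_m(C),A)=0$ since $H_m(C)$ is torsion. So every chain map $K\to E$ is zero.

Let $j\colon C\to E$ be the composite of $\iota^*$ with a homotopy inverse of $\phi_0$. The symmetric structure induced on $E$ by $j$ vanishes: its term $j\phi_0j^*$ is a chain map $K\to E$, and the higher terms vanish for degree reasons. Hence we can do algebraic surgery on $j$ \cite[Section 4]{Ranicki80}. The result $C'$ is bordant to $C$. It is equivalent to the cone of a lift $K\to F$ of $\iota$, where $F$ is the homotopy fiber of $j$. Since $H_i(E)=0$ for $i\ge m$, this lift is bijective on $H_i$ for $i\ge m$.

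Let $Q/B\cong\zz$, and let $R$ be the Ore localization of $A$ at $A_B-\{0\}$. It is flat over $A$. It is a skew Laurent polynomial ring over a skew field, hence a principal ideal domain. We have $F\simeq\cone(\iota)^{2m-*}$, and $\cone(\iota)$ has homology only in degrees $\le m-1$. By the universal coefficient theorem over $R$, the homology of $R\otimes_AF$ lies in degrees $\ge m$. So $K\to F$ becomes an equivalence over $R$. Thus $R\otimes_AH_*(C')=0$, as required. \qed

\begin{lemma}\label{lem:orders}
Let $I\subset A$ be a left ideal such that $A/I$ is small. Then there are a finite subset $\calf\subset I$ and finitely many commuting planes $B_i$ with the following property. Every homomorphism $w\colon Q\to\rr$ either vanishes on some $B_i$, or attains its minimum on the support of some $a\in\calf$ exactly once.
\end{lemma}
\proof Consider translation invariant total preorders $\preceq$ on $Q$. The \emph{kernel} of $\preceq$ is the subgroup $\{x\mid x\preceq0\preceq x\}$. Say that $a\in A$ is \emph{pointed} for $\preceq$ if its support has a unique minimal element.

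We claim that if the kernel $B$ contains no commuting plane, then $I$ contains a pointed element. We use induction on the rank of $B$. If the rank is at most one, choose $B'$ with $Q/B'\cong\zz$ and $B'\cap B=0$. The ideal $I$ contains a non-zero element of $A_{B'}$, and any such element is pointed.

Now let the rank be at least two. The $A_B$-components of those elements of $I$ which are supported in $\{x\succeq0\}$ form a left ideal $J\subset A_B$. It suffices to show $1\in J$. For a non-zero $\psi\colon B\to\rr$, refine $\preceq$ by using $\psi$ to break ties. The refined preorder has a kernel of smaller rank. So $I$ contains an element which is pointed for it. Multiplying on the left by a monomial, we see that $J$ contains an element $1+b$ with $\psi>0$ on the support of $b$.

Fix a Euclidean norm on $B\otimes\rr$. By compactness of the unit sphere, there are $\epsilon>0$ and finitely many $1+b_i\in J$ such that each $\psi$ of norm one is $\ge\epsilon$ on the support of some $b_i$. Given $0\ne y\in B$, apply this to $\psi=-\langle y,-\rangle/|y|$. We have $\overline y\equiv-\overline yb_i$ modulo $J$. For $x$ in the support of $b_i$,
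$$|y+x|^2\le|y|^2-2\epsilon|y|+|x|^2,$$
which is less than $|y|^2$ once $|y|$ is large. Hence $A_B/J$ has finite dimension $e$ over $\ff$. For $x,y\in B$ the commutator $[\overline x,\overline y]\in Z$ acts on it as a scalar with determinant one. If $e>0$, then $[\overline x,\overline y]^e=1$, and so $[\overline x,\overline y]=1$ since $Z$ is torsion-free. But $B$ contains no commuting plane. So $e=0$, and the claim follows.

The preorders form a closed subset of the compact space $\{0,1\}^Q$, via their sets $\{x\succeq0\}$. The condition that a given $a\in I$ is pointed is open. So is the condition that the kernel contains a given commuting plane. By the claim these open sets cover, so finitely many of them cover. Apply this to the preorders defined by homomorphisms $w$. \qed

The next lemma is a version of a theorem of Dwyer \cite{Dwyer}.

\begin{lemma}\label{lem:dwyer}
If $N$ is a finitely generated $\cc\Gamma$-module with $H_0(\Gamma;N)=0$, then $H_*(\Gamma;N)=0$.
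\end{lemma}
\proof By Noetherian induction we may assume that all proper quotients of $N$ are acyclic. Suppose that some $z\in Z$ acts non-trivially. Then $\delta=z-1$ is a non-zero endomorphism which induces zero on homology, and $N/\delta N$ is acyclic. If $\delta$ is injective, it also induces an isomorphism on homology, so $N$ is acyclic. Otherwise $\delta N\cong N/\ker\delta$ is acyclic, and again so is $N$.

If $Z$ acts trivially, then by Nakayama's lemma $N$ is annihilated by an element of $\cc Q$ of augmentation one. So $H_*(Q;N)=0$, and the Hochschild-Serre spectral sequence finishes the proof. \qed

Let $\torus=\hom(Q,\cc^*)$, and let $\widehat Q\subset\torus$ be the compact torus of unitary characters. The elements of $Q$ are invertible functions on $\torus$, and $H^j(\torus;\qq)=H^j(\widehat Q;\qq)=\Lambda^jQ_\qq$.

\begin{lemma}\label{lem:hodge}
Let $Y\subset\torus$ be a closed subvariety, and let $B_i\subset Q$ be finitely many subgroups. Suppose that, for every component $Y'$ of $Y$, every real valuation of $\cc(Y')$ which is trivial on $\cc$ vanishes on some $B_i$. Let $\omega\in\Lambda^jQ_\qq$ lie, for each $i$, in the ideal generated by $B_i$. Then $\omega$ restricts to zero in $H^j(Y;\qq)$.
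\end{lemma}
\proof We use the weight filtration \cite{Deligne}. Choose a resolution $\widetilde Y\to Y$ and a smooth compactification of $\widetilde Y$ whose boundary has simple normal crossings. Poincar\'e residues along the components of the $j$-fold intersections of boundary divisors embed $\operatorname{Gr}^W_{2j}H^j(\widetilde Y)$ into a sum of copies of the coefficient field.

Up to a non-zero constant, the class $\omega$ is represented by a logarithmic form, namely the corresponding combination of products of the forms $d\log x$, $x\in Q$. Its residue along a component of $D_1\cap\ldots\cap D_j$ is $\omega(w_1,\ldots,w_j)$, where $w_a=\ord_{D_a}\colon Q\to\zz$. Every combination of the $w_a$ with positive coefficients is the restriction of a monomial valuation, and so vanishes on some $B_i$. A finite union of proper subspaces of $\rr^j$ cannot contain the positive orthant. Hence all the $w_a$ vanish on one $B_i$, and the residue is zero. So the image of $\omega$ in $H^j(\widetilde Y)$ has weights $<2j$.

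Extend $\widetilde Y\to Y$ to a proper hypercovering by smooth varieties $Y_s$. The kernel of $H^j(Y)\to H^j(\widetilde Y)$ is an iterated extension of subquotients of groups $H^q(Y_s)$ with $q<j$, so it has weights $\le2j-2$. Hence the image of $\omega$ in $H^j(Y)$ has weights $<2j$. But $H^j(\torus)$ is pure of weight $2j$, and morphisms of mixed Hodge structures are strict. So this image is zero. \qed

\noindent{\bf Proof of Theorem \ref{the:vanishing}:}
The ring $A$ is the directed union of the rings $\cc\Gamma[1/f]$ for non-zero self-adjoint $f\in\cc Z$. The complex $C'$ and the bordism in Lemma \ref{lem:surgery} are given by finitely many matrices and equations. So for some $f$ the symmetric signature of $(M,r)$ in $L^{2m}(\cc\Gamma[1/f])$ is represented by a complex $C''$ with $A\otimes C''\cong C'$. The homology of $C''$ has a finite filtration with quotients $(\cc\Gamma/I_\nu)[1/f]$, for left ideals $I_\nu\subset\cc\Gamma$. Each $A/AI_\nu$ is small.

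Apply Lemma \ref{lem:orders} to each $AI_\nu$. We get finite sets $\calf_\nu$, which lie in $I_\nu$ after clearing central denominators. Let $B_1,\ldots,B_s$ be all the commuting planes which occur. Write each $a\in\calf_\nu$ as $\sum a_x\overline x$ with $a_x\in\cc Z$.

Characters of finite order are Zariski dense in $\hom(Z,\cc^*)$. So we can choose one, say $\zeta$ of order $\ell$, at which $f$ and all non-zero $a_x$ do not vanish. It extends to a unitary character of $p^{-1}(\ell Q)$. Inducing this character gives a unitary representation $\rho$ of $\Gamma$, of finite dimension $e$, on which $Z$ acts by $\zeta$. For $\chi\in\torus$ put $\rho_\chi=\rho\otimes(\chi\circ p)$. It extends to $\cc\Gamma[1/f]$. Define
$$Y=\bigcup_\nu\ \{\chi\in\torus\mid\det\rho_\chi(a)=0\text{ for all }a\in\calf_\nu\}.$$

This variety satisfies the assumption of Lemma \ref{lem:hodge}. Indeed, let $Y'$ be a component, contained in the $\nu$-th set, and let $\chi\colon Q\to\cc(Y')^*$ be its generic point. Suppose that a valuation $w$ vanishes on no $B_i$. Then $w$ attains its minimum on the support of some $a\in\calf_\nu$ at a unique point $x$. Hence $\chi(x)^{-1}\rho_\chi(a)$ is the sum of the invertible constant matrix $\zeta(a_x)\rho(\overline x)$ and a matrix whose entries have positive valuation. So $\det\rho_\chi(a)\ne0$, a contradiction.

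Let $\chi\notin Y$, and let $\cc^e_\chi$ be the right module of row vectors for $\rho_\chi$. Each $I_\nu$ contains an element which acts invertibly on $\cc^e_\chi$. So $\cc^e_\chi\otimes_{\cc\Gamma}\cc\Gamma/I_\nu=0$. Lemma \ref{lem:dwyer}, applied to $\cc^e_\chi\otimes_\cc\cc\Gamma/I_\nu$, shows that all groups $\Tor_q^{\cc\Gamma}(\cc^e_\chi,\cc\Gamma/I_\nu)$ vanish. Since $f$ acts invertibly on $\cc^e_\chi$, they do not change when $f$ is inverted. By the universal coefficient spectral sequence, $\cc^e_\chi\otimes C''$ is acyclic.

The unitary family $(\rho_\chi)_{\chi\in\widehat Q}$ is a homomorphism of rings with involution $\cc\Gamma[1/f]\to M_e(C(\widehat Q))$. It sends the symmetric signature to a class
$$\xi\in L^{2m}\bigl(M_e(C(\widehat Q))\bigr)\cong K^0(\widehat Q).$$
This class is the index of the family of signature operators twisted by the $\rho_\chi$ \cite{Lusztig}, \cite{Kasparov}. The flat bundle of $\rho$ has Chern character $e$. So Lusztig's index computation shows that the component of $\ch(\xi)$ in $H^{2k}(\widehat Q;\qq)=\Lambda^{2k}Q_\qq$ is a non-zero constant times
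$$\lambda=\bigl(p_*r_*(\call(M)\cap[M])\bigr)_{2k}.$$
Over a compact set $X\subset\widehat Q-Y$ the complex $C''$ gives an exact, hence contractible, complex of vector bundles. So $\xi|_X=0$ and $\lambda|_X=0$.

Fix a generator $\mathrm{vol}$ of $\Lambda^dQ$. Define $\omega\in\Lambda^{d-2k}Q_\qq$ by $\mu\wedge\omega=\langle v,\mu\rangle\cdot\mathrm{vol}$ for all $\mu\in\Lambda^{2k}Q_\qq$. If $x,y$ is a basis of $B_i$, the assumption on $v$ gives $x\wedge y\wedge\omega=0$. So $\omega$ lies in the ideal generated by $B_i$. By Lemma \ref{lem:hodge}, $\omega$ vanishes on $Y$, and hence on the real algebraic set $Y\cap\widehat Q$.

Triangulate $\widehat Q$ with $Y\cap\widehat Q$ as a subcomplex. Then $\omega$ vanishes on a regular neighborhood of this subcomplex, and $\lambda$ vanishes on the closure of its complement. Hence $\lambda\wedge\omega=0$, that is, $\sign_{p^*v}(M,r)=\langle v,\lambda\rangle=0$. \qed

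\noindent{\bf Proof of Theorem \ref{the:conditions} (b):}
Let $T\to BG$ be a connected mapping torus with fiber $F$. If its dimension is odd, then $\sign_{p^*v}$ is zero for degree reasons. So let the dimension be $2m$. Replace $G$ by $\pi_1(T)$ and $Q$ by the image of $\pi_1(T)$. The assumption on $v$ is preserved. Now $G$ is finitely generated and $p$ is surjective.

Let $N=\ker(p)$, and let $Z$ be $N/[G,N]$ modulo torsion. The corresponding quotient $\Gamma$ of $G$ is a central extension of $Q$ by the finitely generated free abelian group $Z$. In the exact sequence
$$H_2(BG)\to\Lambda^2Q\to N/[G,N]$$
the second map is given by commutators. So $\overline x$ and $\overline y$ commute in $\Gamma$ if and only if $x\wedge y$ lies in the image of $H_2(BG;\qq)$. Thus $v$ satisfies the assumption of Theorem \ref{the:vanishing} for $\Gamma$. It also does so for $\Gamma\times\zz$, viewed as a central extension of $Q$ by $Z\times\zz$.

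The projection $T\to S^1$ gives a reference map $T\to B(\Gamma\times\zz)$. The associated covering is a $\Gamma$-covering of $F\times\rr$, so its homology is a Noetherian $\cc\Gamma$-module. This homology therefore contains no copy of $\cc[\Gamma\times\zz]$, and is a torsion module. Theorem \ref{the:vanishing} shows that $\sign_{p^*v}$ vanishes on $T$. \qed

\section{Nilpotent groups of class two}

\noindent{\bf Proof of Corollary \ref{cor:nilpotent}:}
The quotient $Q=G/Z$ is free abelian. Let $p\colon G\to Q$ be the projection. As in the last proof, $x\wedge y$ lies in the image of $H_2(BG;\qq)$ if and only if the lifts of $x$ and $y$ commute.
\\[1mm]
(a) If $u$ is non-zero on a torus, then $\sign_u$ is non-zero on the mapping tori $T^2\times(\cc\mathbb P^2)^j$. Conversely, suppose that $u$ vanishes on all tori. In Ganea's exact sequence
$$Z\otimes H_1(BG)\to H_2(BG)\to H_2(BQ)$$
the image of the first map is generated by tori. Hence $u=p^*v$ for some $v$. If the lifts of $x$ and $y$ commute, they define a torus, so $v(x,y)=0$. Now Theorem \ref{the:conditions} (b) applies.
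\\[1mm]
(b) The image of $H_2(BG;\qq)$ contains no non-zero element $x\wedge y$. So Theorem \ref{the:conditions} (b) applies to every $v$ of positive even degree. In degree zero we have the ordinary signature, which is additive. The converse is Theorem \ref{the:conditions} (a). \qed

The following two examples prove Corollary \ref{cor:examples}.

\begin{example}\em
For $d\ge2$ let $G_d$ be generated by $x_1,\ldots,x_d$ and central elements $z_3,\ldots,z_{2d-1}$, subject to
$$[x_i,x_j]=z_{i+j}\qquad(i<j).$$
It is a central extension of $Q=\zz^d$ by $Z=\zz^{2d-3}$. A subgroup of $Q$ of rank two contains vectors $x,y$ whose first non-zero coordinates are in places $i<j$. The coefficient of $z_{i+j}$ in $[\overline x,\overline y]$ is the product of these two coordinates. So there are no commuting planes, and $\sign_{p^*v}$ is additive for every $v$ of even degree.

By Nomizu's theorem \cite{Nomizu}, $H^*(BG_d;\qq)$ is the cohomology of the associated Lie algebra. Hence the kernel of $p^*$ is the ideal generated by the $2d-3$ components of the extension class. The image of $p^*$ in degree $2k$ therefore has dimension at least
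$$\binom d{2k}-(2d-3)\binom d{2k-2},$$
which is positive for large $d$. Choose $u=p^*v\ne0$ of degree $2k$, and choose $(M,r)$ with $\sign_u(M,r)\ne0$. For $t\ge1$ the formulas $x_i\mapsto x_i^t$ and $z_s\mapsto z_s^{t^2}$ define an endomorphism $\delta_t$ of $G_d$, and
$$\sign_u(M,B\delta_t\circ r)=t^{2k}\cdot\sign_u(M,r).$$
This proves Corollary \ref{cor:examples} (a). In particular, $\sign_u$ is not a linear combination of signatures with coefficients in flat hermitian bundles. Nevertheless it shows that neither $M$ nor any finite covering of $M$ is an open book.

For $k=1$ one can take $d=4$. The group $G_4$ is the largest class two quotient of the fundamental group of the surface of genus two. So the fundamental class of this surface already gives an additive higher signature on that nilpotent quotient.
\end{example}

\begin{example}\em
After introducing new variables, a system of polynomial equations over $\zz$ takes the form $f_j(t_1,\ldots,t_l)=0$ with all $f_j$ of degree at most two. Let $E=\zz^{l+1}$ with basis $e_0,\ldots,e_l$. Choose integral linear forms $b_j$ on $E\otimes E$ with $b_j(\eta\otimes\eta)=f_j(t)$ for $\eta=(1,t_1,\ldots,t_l)$. Put $Q=E\oplus E$, so that
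$$\Lambda^2Q=\Lambda^2E\oplus(E\otimes E)\oplus\Lambda^2E.$$
Let $K\subset E\otimes E$ consist of the symmetric tensors annihilated by all $b_j$. Let $G$ be the central extension of $Q$ by the free abelian group $\Lambda^2Q/K$ whose commutator map is the projection. Let $v\colon\Lambda^2Q\to\zz$ be the coefficient of $e_0\otimes e_0$, and put $u=p^*v$.

Lifts of $x$ and $y$ commute if and only if $x\wedge y\in K$. A non-zero element of $E\otimes E$ is decomposable in $\Lambda^2Q_\qq$ if and only if it is a tensor of rank one. So the non-zero decomposable elements of $K_\qq$ are the non-zero multiples of the tensors $\eta\otimes\eta$ with $\eta\ne0$ and $b_j(\eta\otimes\eta)=0$ for all $j$. The form $v$ is non-zero on such an element exactly when $\eta_0\ne0$. Hence $u$ is non-zero on some torus if and only if the system has a rational solution. Corollary \ref{cor:examples} (b) now follows from Corollary \ref{cor:nilpotent} (a).
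\end{example}

\end{document}
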